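# Optimal estimation and prediction of principal component scores under dependent noise in high-dimensional settings

Claude

*Autonomous unpublished manuscript*

**Abstract.** The accuracy of sample principal component (PC) scores in large matrices is well understood, but it does not tell us how accurately the underlying scores can be estimated. We answer this question for a rectangular data matrix with a signal of any fixed rank, general distributions of scores and loadings, and rotationally invariant noise with a general spectrum. The noise class includes Gaussian samples whose covariance has a general spectrum and uniformly random eigenvectors. We prove an explicit formula for the limiting mutual information at every signal strength. It gives an upper bound on the accuracy of every estimator of the scores and loadings. With arbitrarily weak side information, which removes the ambiguity of signs and labels, the bound is attained for both training and new samples. The proof rests on a maximum principle for a matrix resolvent identity and does not require a convex interaction.

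## 1. Introduction

In genetics, PC scores stand in for the unobserved ancestry of each subject. Lee, Zou and Wright [14] studied them in the spiked population model with $p$ variables, $n$ samples and $p/n\to\gamma$. For a population eigenvalue $\lambda>1+\sqrt\gamma$, they showed that the squared correlation between sample and population scores tends to $1-\gamma/(\lambda-1)^2$. They also found the factor by which scores of new samples shrink. They noted that real data have more dependence than this model allows, and asked for a theory of eigenvectors in more general settings.

For PCA itself, such a theory now exists. It covers the generalized spiked model [2, 9] and rotationally invariant noise [6]. However, PCA can be improved by using the distributions of scores and loadings [12, 25]. The remaining question is how much any method can learn from the data.

For independent Gaussian noise entries, the answer is a variational formula, known as the replica formula, which has been proved for every fixed rank [7, 15, 17, 23]. For rotationally invariant noise, formulas for symmetric matrices with a rank one signal were predicted in [4, 5], and an algorithm that is optimal within a class of iterations was found in [10]. Chen et al. [8] recently gave a prediction for rectangular matrices with a rank one signal, using the nonrigorous replica method. Related rigorous work treats linear regression at high temperature [16] and spin glasses without a planted signal [13, 18].

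The introductory example of [14] shows the generality that is needed. It has three strata, with mean vectors drawn from three possible values. After centering, the signal has rank two. The two scores of a subject are dependent, and neither scores nor loadings are Gaussian. The estimation error is therefore described by two matrices, which need not commute, and their interaction is not convex even for white noise.

In this paper, we solve the rectangular problem for every fixed rank and a general noise spectrum. We assume neither a weak signal nor uniqueness of a fixed point. Section 2 states the results, Section 3 gives examples, and Section 4 discusses the method and its limits. All proofs are in Section 5.

## 2. Method

### 2.1. General setting

We write $|\cdot|$ for the Euclidean or Frobenius norm, $\|\cdot\|$ for the operator norm, and $\preceq$ for the order on symmetric matrices. We observe the $p\times n$ matrix
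$$Y=\frac{U\Theta V^T}{\sqrt{pn}}+N. \tag{1}$$
Here $U$ is the $p\times k$ matrix of loadings, $V$ is the $n\times k$ matrix of scores, and $\Theta$ is a fixed $k\times k$ matrix. We let $p/n\to\gamma\in[1,\infty)$, with $p=n$ if $\gamma=1$. Transposition covers $\gamma<1$.

**Assumption 1.** $U$, $V$ and $N$ are independent. The rows of $U$ and $V$ are i.i.d. with fixed laws $P_u$ and $P_v$. Each law has second moment matrix $I$, nonsingular covariance and finite fourth moments.

**Assumption 2.**

(i) The law of $N$ is invariant under left and right multiplication by orthogonal matrices.

(ii) The empirical law of the $n$ singular values of $N$ converges in probability to a compactly supported law $\mu$ with a density. Each moment of $\|N\|$ is bounded in $n$. If $\gamma>1$, the least singular value is bounded away from zero with probability tending to one.

(iii) $N$ has a $C^1$ density $f_n$. Put $\mathcal S=-n^{-1}\nabla\log f_n(N)$. For each $\varepsilon>0$ there is a polynomial $f$ with
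$$\limsup_n n^{-1}\mathbb E|\mathcal S-Nf(N^TN)|^2\le\varepsilon .$$

### 2.2. Sample singular values and vectors

Add to $[0,\infty)$ an isolated point $\circ$, which represents the kernel of $Y^T$ and is omitted when $\gamma=1$. Let $\pi=\mu+(\gamma-1)\delta_\circ$. A *matrix function* $F$ has $2k\times2k$ values on $[0,\infty)$, with blocks indexed by $u$ and $v$, and a $k\times k$ value $F(\circ)=F_{uu}(\circ)$. A *pair* $R=(R_u,R_v)$ of $k\times k$ matrices is identified with the function equal to $\operatorname{diag}(R_u,R_v)$ on $[0,\infty)$ and to $R_u$ at $\circ$. Define
$$\tau(F)=\Big(\frac1\gamma\int F_{uu}\,d\pi,\ \int F_{vv}\,d\mu\Big),\qquad \operatorname{Tr}F=\int\operatorname{tr}F\,d\pi,\qquad \mathcal L(F)=\int\log\det F\,d\pi .$$
A *profile* is a positive definite matrix function $A$ with $\operatorname{Tr}A<\infty$ and $\tau(A^{-1})\preceq I$.

Let $g(z)=\int z(z^2-t^2)^{-1}\mu(dt)$ and $\tilde g(z)=g(z)+(\gamma-1)/z$. Using their boundary values at $z=s+i0$, set
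$$A_*(s)=I+\frac1\gamma\begin{pmatrix}|g|^2\,\Theta\Theta^T&-\sqrt\gamma\operatorname{Re}(g+\tilde g)\,\Theta\\ -\sqrt\gamma\operatorname{Re}(g+\tilde g)\,\Theta^T&|\tilde g|^2\,\Theta^T\Theta\end{pmatrix}, \tag{2}$$
and $A_*(\circ)=I+(1-\gamma^{-1})\int t^{-2}\mu(dt)\,\Theta\Theta^T$.

Write $Y=\sum_{j\le n}s_ja_jb_j^T$ for the singular value decomposition, and complete the $a_j$ to an orthonormal basis. Put $w_j=(U^Ta_j,V^Tb_j)$ for $j\le n$. For $j>n$, put $w_j=U^Ta_j$ and $s_j=\circ$.

**Lemma 1.** *Under Assumptions 1 and 2:*

(i) *The measure $n^{-1}\sum_jw_jw_j^T\delta_{s_j}$ converges weakly in probability to a deterministic measure $\nu$. The part of $\nu$ that is absolutely continuous with respect to $\pi$ has density $A_*^{-1}$.*

(ii) *$A_*$ is a profile. There are laws $\mathbb Q_n$, invariant as in Assumption 2(i), such that*
$$\limsup_n n^{-1}\mathbb E\operatorname{KL}(P_{Y|U,V}\,\|\,\mathbb Q_n)\le\tfrac12\mathcal L(A_*).$$

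The singular part of $\nu$ accounts for the outlying singular vectors used by PCA. The function $A_*$ describes the information in all the others.

### 2.3. Mutual information

For $X\sim P_u$ and an independent standard Gaussian vector $z$, let $i_u(R_u)$ be the mutual information between $X$ and $R_u^{1/2}X+z$. Let $e_u(R_u)$ be the mean posterior covariance of $X$. Define $i_v,e_v$ in the same way, and put $i=\gamma i_u+i_v$ and $e=(e_u,e_v)$.

For a profile $A$ and pairs $R,\Gamma\succeq0$, define
$$\Psi_A(R,\Gamma)=i(R)+\tfrac12\mathcal L(A+\Gamma)-\tfrac12\mathcal L(I+R+\Gamma).$$
With $m_A(\Gamma)=\tau((A+\Gamma)^{-1})$, its stationarity equations are
$$e(R)=m_A(\Gamma)=(I+R+\Gamma)^{-1}. \tag{3}$$
We call the common value the *error* of the solution. Set
$$\mathcal I(A)=\min\{\Psi_A(R,\Gamma):\ R,\Gamma\succeq0\text{ solve (3)}\}. \tag{4}$$
Equations (3) can also be written as $R=r_A(\Gamma)$ and $\Gamma=\zeta(R)$, where
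$$r_A(\Gamma)=m_A(\Gamma)^{-1}-I-\Gamma,\qquad \zeta(R)=e(R)^{-1}-I-R .$$

**Lemma 2.** *For every profile $A$, the solutions of (3) form a nonempty compact set. Moreover:*

(i) *If $R,\Gamma\succeq0$ and the differences $r_A(\Gamma)-R$ and $\zeta(R)-\Gamma$ are both $\succeq0$ or both $\preceq0$, then $\Psi_A(R,\Gamma)\ge\mathcal I(A)$.*

(ii) *Let $E$ be the error of a minimizer in (4). If $H$ is a pair, $H\succeq0$ or $H\preceq0$, and $A+H$ is a profile, then $\mathcal I(A+H)\le\mathcal I(A)+\frac12\operatorname{Tr}(HE)$.*

For a pair $H\succeq0$, let $y_H$ denote the side information $(UH_u^{1/2}+Z_u,\,VH_v^{1/2}+Z_v)$, with independent standard Gaussian matrices $Z_u,Z_v$.

**Theorem 1.** *Under Assumptions 1 and 2, for every $H\succeq0$,*
$$\frac1n\,I(U,V;\,Y,y_H)\to\mathcal I(A_*+H).$$
*In particular, $n^{-1}I(U,V;Y)\to\mathcal I(A_*)$.*

### 2.4. Estimated and predicted PC scores

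Let $E_n(h)$ be the pair of mean posterior covariances of a row of $U$ and a row of $V$, given $(Y,y_{hI})$. These are the smallest possible mean squared error matrices.

**Theorem 2.** *Under Assumptions 1 and 2, the errors of the minimizers in (4) for $A=A_*$ have a least element $E^*=(E_u^*,E_v^*)$, and:*

(i) *$\lim_{h\downarrow0}\limsup_n|E_n(h)-E^*|=0$.*

(ii) *Let $\Pi$ be any orthogonal projection on $\mathbb R^n$ of bounded rank that is computed from $Y$. Then*
$$n^{-1}\mathbb E\,V^T\Pi V\preceq I-E_v^*+o(1).$$
*The corresponding bound holds for $U$.*

When $k=1$ and the scores are centered, part (ii) bounds the limiting mean squared correlation between $V$ and any estimator by $1-E_v^*$.

Now regard the last column of $Y$ as a new sample, for which there is no side information.

**Corollary 1.** *The smallest mean squared error matrix for the last row of $V$, given $Y$ and the side information on the other rows, tends to $E_v^*$ as $n\to\infty$ and then $h\downarrow0$.*

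The posterior means for training and new samples thus have the same limiting second moment, $I-E_v^*$, and need no relative shrinkage adjustment.

## 3. Examples

**Trace ensembles.** Suppose $f_n(N)\propto\exp\{-n\operatorname{tr}\varphi(N^TN)\}$, where $\varphi$ is a nonconstant polynomial with positive leading coefficient. Assumption 2(iii) holds with $f=2\varphi'$, and part (ii) is standard for these ensembles [20]. The support of $\mu$ may have several components.

**Correlated variables.** Suppose $N=O\Sigma^{1/2}Z/\sqrt n$, where $Z$ is standard Gaussian and $O$ is an independent, unobserved Haar orthogonal matrix. This is a generalized spiked population model with random population eigenvectors.

**Lemma 3.** *If the spectrum of $\Sigma$ lies in a fixed compact subset of $(0,\infty)$ and has a limiting distribution, then this noise satisfies Assumption 2, after transposition if $p<n$.*

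**White noise.** For $\Sigma=I$ we have $|g|^2=1$, $|\tilde g|^2=\gamma$ and $\operatorname{Re}(g+\tilde g)=s$ on the support of $\mu$. The Marčenko–Pastur equation then shows that solutions of (3) satisfy the known equations
$$R_u=\gamma^{-1}\Theta(I-E_v)\Theta^T,\qquad R_v=\Theta^T(I-E_u)\Theta,\qquad E=e(R).$$

**When PCA is optimal.** Suppose $N$ has no outliers, and the singular part of $\nu$ consists of finitely many atoms outside the support of $\mu$. By Lemma 1, the outlying singular vectors of $Y$ capture the fraction $I-m_{A_*}(0)$ of $(U,V)$.

If $P_u$ and $P_v$ are standard Gaussian, then $\zeta=0$ and $E^*=m_{A_*}(0)$. PCA therefore attains the bound of Theorem 2, whatever the noise spectrum.

Conversely, suppose $m_{A_*}(0)\prec I$, so that every solution has $R\succ0$. If $E^*=m_{A_*}(0)$, then $\Gamma=\zeta(R)=0$, so the posterior means in the two Gaussian channels are linear. This forces both laws to be standard Gaussian. For all other laws, $E^*$ is strictly smaller than the error of PCA in some direction.

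## 4. Discussion and conclusions

Theorems 1 and 2 reduce the limits of PC score estimation to equations for two pairs of $k\times k$ matrices. The proof has four steps.

1. We replace the data by an observed rotation that carries the signal to a Gaussian vector.
2. We show that only the conditional precision $A$ of that vector matters, and that the mean posterior covariance has the form $(A+\Gamma)^{-1}$.
3. A maximum principle over all precisions $A$ gives the upper bound in (4). This step handles the noncommuting matrices and the lack of convexity.
4. Removing a small fraction of the variables and samples gives the lower bound.

Several ingredients have precedents. The function $\Psi_A$ has the form of the expectation consistent free energy of Opper and Winther [19]. Identifying a limit by a differential equation and concavity is the approach of Chen, Mourrat and Xia [7]. Step 4 is a macroscopic version of the scheme of Aizenman, Sims and Starr [1]. The use of weak Gaussian observations to obtain concentration follows [3, 11].

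Some limitations remain. Attainment of the bound in Theorem 2 is proved in general only with vanishing side information. The optimal estimator is a posterior mean, and we make no claim that it can be computed efficiently. Rotational invariance models the spectrum of the dependence, but not known local structure such as the positions of genetic markers. Finally, our formula uses its own parametrization, which we have not translated term by term into that of [8].

## 5. Proofs

### 5.1. Notation

Constants are denoted by $\kappa$ and may change from line to line. We regard $x=(U,V)$ as a vector in $\mathcal H=\mathbb R^{p\times k}\times\mathbb R^{n\times k}$. The group $\mathbb O=O(p)\times O(n)$ acts from the left. Pairs act on each row and commute with $\mathbb O$.

For an operator $D$ on $\mathcal H$, let $\tau(D)$ be the pair of averages of its diagonal $k\times k$ blocks. This is the orthogonal projection onto pairs. Put $[a,b]=\tau(ab^T)$. Let $\hat a$ be the pair of orthonormal polar factors of $a$, chosen uniformly when not unique. We will use the fact that two orthonormal $k$-frames at distance $\eta$ are related by a rotation within $\kappa\eta$ of the identity in operator norm.

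A *step profile* takes finitely many values $A_l$ on cells of $\pi$-mass $\alpha_l>0$, with $\{\circ\}$ as a separate cell. It defines an operator, also written $A$. This operator acts as $A_l$ on the $j$th rows of the two components for $\alpha_ln+o(n)$ indices $j\le n$, and as $A(\circ)$ on the remaining rows.

**The frame model.** A sequence of operators $(T,A)$ is *admissible* if $\kappa^{-1}I\preceq A^{-1}\preceq T\preceq\kappa I$ and $\tau(T)\to I$. Let $M\sim N(0,T-A^{-1})$ and $w\mid M\sim N(M,A^{-1})$, independently of $x$. Draw $O$ uniformly from $\{O\in\mathbb O:O\hat x=\hat w\}$. We observe $(O,M)$. Put $\tilde x=O^Tw$, so that $\mathbb E|\tilde x-x|^2=o(n)$.

If $w$ were standard Gaussian and independent of $M$, then $O$ would be Haar distributed and independent of $(x,\tilde x)$. Let $\tilde P$ be the law of $(x,\tilde x)$ in that case. Given $M$, the density of $(x,\tilde x,O)$ with respect to $\tilde P\otimes\text{Haar}$ is therefore $L(O\tilde x,M)$, where
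$$L(w,M)=(\det A)^{1/2}\exp\{-\tfrac12\langle w-M,A(w-M)\rangle+\tfrac12|w|^2\}.$$
Put $Z(O,M)=\int L(O\tilde x,M)\,d\tilde P$. The posterior is
$$\exp\{-\tfrac12\langle\tilde x,(K-I)\tilde x\rangle+\langle\beta,\tilde x\rangle-\Lambda(K,\beta)\}\,d\tilde P, \tag{5}$$
where $K=O^TAO$, $\beta=O^TAM$, and $\Lambda$ is the log normalizing constant.

More generally, call an experiment on $x$ *quadratic* if its posterior has the form (5), with $\kappa^{-1}I\preceq K\preceq\kappa I$, $\mathbb E|\beta|^4+\mathbb E|\tilde x|^4\le\kappa n^2$ and $\mathbb E|\tilde x-x|^2=o(n)$. Here $\tilde P$ may also be the product of the reference laws for two groups of rows, each of size proportional to $n$. Let $J$ be the expected relative entropy of the posterior with respect to $\tilde P$. In the frame model,
$$J(T,A)=\tfrac12\log\det A-\mathbb E\log Z+o(n),\qquad \mathbb E\log Z\ge0. \tag{6}$$

Observing $M$ is equivalent to observing $(A-T^{-1})^{1/2}w$ in standard Gaussian noise. The derivative formulas for Gaussian channels [21] thus show that $J(T,\cdot)$ is concave, with
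$$\nabla_AJ=\tfrac12C,\qquad C=\mathbb E\operatorname{Cov}(w\mid O,M)\preceq A^{-1}. \tag{7}$$
For fixed $T$, the operator $C$ decreases as $A$ increases. We write $E=\tau(C)$ and $\bar w=\mathbb E(w\mid O,M)$.

### 5.2. Propositions

The following statements hold for all admissible sequences, so their error terms are uniform under common bounds.

**Proposition 1.** (i) *In a quadratic experiment, $J=I(x;\text{data})+o(n)$. Suppose $(K',\beta')$ obeys the same bounds and $\|K'-K\|+|\beta'-\beta|/\sqrt n\to0$ in probability. Then*
$$\mathbb E\Lambda(K',\beta')=\mathbb E\Lambda(K,\beta)+o(n),\qquad I(x;K',\beta')\ge J-o(n).$$

(ii) *In the frame model, $\mathbb E|\Lambda-\mathbb E\Lambda|=o(n)$.*

**Proposition 2.** *If $(T,A)$ and $(T',A)$ are admissible, then $J(T,A)=J(T',A)+o(n)$. For a pair $R\succeq0$, $J(I,I+R)=n\,i(R)+o(n)$.*

**Proposition 3.** *Let $(T,A(h))$, $0\le h\le2$, be admissible, with $A(h+\delta)\succeq A(h)+\delta I$ for $\delta\ge0$. There are uniformly bounded pairs $\Gamma_n(h)\succeq0$ such that each of*
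$$\mathbb E\|\operatorname{Cov}(w\mid O,M)\|,\qquad \sup_{\|D\|\le1}\mathbb E\big|\langle\bar w,D\bar w\rangle-\mathbb E\langle\bar w,D\bar w\rangle\big|,\qquad \big\|C-(A(h)+\Gamma_n(h))^{-1}\big\|_1$$
*has integral $o(n)$ over $h\in[0,1]$. Here $\|\cdot\|_1$ is the trace norm.*

**Proposition 4.** *If $A$ is a step profile with $\tau(A^{-1})\prec I$, then $J(T,A)/n\to\mathcal I(A)$.*

### 5.3. Proof of Lemma 1

(i) Let $\mathbf Y,\mathbf N,\boldsymbol\Theta$ be the symmetric dilations of $Y,N,\Theta$, and let $\mathbf X=\operatorname{diag}(U/\sqrt p,V/\sqrt n)$. By invariance,
$$\mathbf X^T(z-\mathbf N)^{-1}\mathbf X\to\mathbf g=\operatorname{diag}(\gamma^{-1}\tilde gI,\,gI)$$
in probability. The Woodbury identity gives $\mathbf X^T(z-\mathbf Y)^{-1}\mathbf X\to\mathbf G=(\mathbf g^{-1}-\boldsymbol\Theta)^{-1}$.

On $(0,\infty)$, the measure with transform $\mathbf G$ is $\frac12D\nu D$, where $D=\operatorname{diag}(\gamma^{-1/2}I,I)$. The measure with transform $\mathbf g$ is $\frac12D^2\mu$ there. Since
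$$\operatorname{Im}\mathbf G=(I-\mathbf g\boldsymbol\Theta)^{-1}(\operatorname{Im}\mathbf g)(I-\mathbf g\boldsymbol\Theta)^{-*},$$
the inverse of $d\nu/d\mu$ is $B^*B$ with $B=D^{-1}(I-\mathbf g\boldsymbol\Theta)D$. This is (2).

If $\gamma=1$, there is no atom at zero, because $\eta\|\mathbf G(i\eta)\|\le\eta|g(i\eta)|\to0$.

If $\gamma>1$, projecting $Yb$ onto $\ker N^T$ shows that $|\Theta V^Tb|/\sqrt n\le\kappa|Yb|$ for all $b$, with probability tending to one. Hence $|Nb|\le\kappa|Yb|$, and the singular values of $Y$ stay away from zero. It follows that $\nu(\circ)=\gamma\lim_{\eta\downarrow0}i\eta\,\mathbf G_{uu}(i\eta)=(\gamma-1)A_*(\circ)^{-1}$.

The total mass of $\nu$ gives $\tau(A_*^{-1})\preceq I$.

(ii) The signal is $\hat U\Theta_n\hat V^T$, where $\Theta_n\to\Theta$ in $L^2$. Let $G=(G_u,G_v)$ be an independent standard Gaussian vector in $\mathcal H$. Let $\mathbb Q_n$ be the law of $Y'=N+\hat G_u\Theta_n\hat G_v^T$. By invariance, the expected relative entropy in question is
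$$I(\Theta_n,G;Y')\le I(\Theta_n;Y'\mid G)+I(G;Y'\mid\Theta_n).$$

We use the Gaussian logarithmic Sobolev inequality in the following form. If a density $f$ on $\mathbb R^d$ has finite Fisher information, $\sigma=-\nabla\log f$ and $B\succ0$, then its entropy is at least
$$\tfrac d2\log(2\pi e)-\tfrac12\{\log\det B+\mathbb E\langle\sigma,B^{-1}\sigma\rangle-d\}. \tag{8}$$
Given $G$, the matrix $\Theta_n$ shifts a $k\times k$ corner of $N$, whose conditional Fisher information given the other entries is $O(n^3)$. So (8) and the Gaussian upper bound on entropy give $I(\Theta_n;Y'\mid G)=O(\log n)$.

Next apply (8) to the conditional law of $G$ given $(Y',\Theta_n)$. Its negative score has first component
$$\sigma_u=G_u-n(d\hat G_u)^*[\mathcal S\hat G_v\Theta_n^T],$$
and a similar second component. The derivative $d\hat G_u$ of the polar map has norm at most $\kappa/s_{\min}(G_u)$. Taking $B=I$ gives the bound $\kappa n(1+|\Theta_n|^2)$ on the conditional information. We may therefore treat $\Theta_n$ as a deterministic sequence tending to $\Theta$.

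On directions orthogonal to the columns of $G_u$, the derivative is right multiplication by $(G_u^TG_u)^{-1/2}$. Also $\mathbb E(|\hat G_u^T\mathcal S\hat G_v|^2\mid G)=O(1/n)$. Thus, up to $o(\sqrt n)$ in $L^2$,
$$\sigma=\big(G_u-\gamma^{-1/2}\mathcal SG_v\Theta^T,\ G_v-\gamma^{-1/2}\mathcal S^TG_u\Theta\big).$$

Replace $\mathcal S$ by $Nf(N^TN)$, and replace each factor $N$ by $Y'$ minus the signal. The inner products that arise converge by (i). In the singular bases of $Y'$, we conclude that $\sigma_j$ is approximated by $F(s_j)w_j$ for a deterministic polynomial matrix function $F$. The total mean squared error is at most $\kappa\varepsilon n+o(n)$.

As $\varepsilon\to0$, these functions are Cauchy in $L^2(\nu)$. Call their limit $F_*$. For bounded continuous $B$, integration by parts given $Y'$ yields
$$\mathbb E\sum_j\langle\sigma_j,B(s_j)w_j\rangle=\mathbb E\sum_j\operatorname{tr}B(s_j).$$
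Hence $F_*\,d\nu=I\,d\pi$. It follows that $F_*=A_*$ $\pi$-almost everywhere, and $F_*\,d\nu\,F_*^T=A_*\,d\pi$. In particular $\operatorname{Tr}A_*<\infty$.

For bounded continuous $B\succ0$ with bounded inverse, (8) now gives
$$\limsup_n n^{-1}I(G;Y')\le\tfrac12\{\mathcal L(B)+\operatorname{Tr}(B^{-1}A_*-I)\}.$$
Truncating $A_*$ and approximating it by such $B$ completes the proof. ∎

### 5.4. Proof of Lemma 2

Let $F=(A+\Gamma)^{-1}$ and $m=\tau(F)$. The derivative of $r_A$ in a direction $X\succeq0$ is
$$m^{-1}\tau\big((F-m)X(F-m)\big)m^{-1}\succeq0.$$
The derivative of $e$ is $-\mathbb E(\operatorname{Cov}X\operatorname{Cov})$ by [21], where $\operatorname{Cov}$ is the posterior covariance. So the same computation applies to $\zeta$. Both maps are thus continuous and increasing, and both are $\succeq0$ at zero. Jensen's inequality gives $r_A\preceq\tau(A)-I$, which proves compactness. It also gives $\mathcal L(F)\le\mathcal L(m)$, so that
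$$\Psi_A(r_A(\Gamma),\Gamma)\ge0. \tag{9}$$

With respect to $\operatorname{Tr}$, the two partial gradients of $2\Psi_A$ are
$$(I+R+\zeta(R))^{-1}-(I+R+\Gamma)^{-1},\qquad (I+r_A(\Gamma)+\Gamma)^{-1}-(I+R+\Gamma)^{-1}.$$
Suppose both differences in (i) are $\succeq0$. The iterates of $(R,\Gamma)\mapsto(r_A(\Gamma),\zeta(R))$ then increase and are bounded, so they converge to a solution. On the segment between two successive iterates, both gradients are $\preceq0$. Hence $\Psi_A$ decreases along the iteration. The other case follows by reversing the order. This proves (i), and starting from $(0,0)$ proves existence.

For $H\succeq0$ we have
$$r_{A+H}(\Gamma)=r_A(\Gamma+H)+H\succeq r_A(\Gamma)+H. \tag{10}$$
So for either sign of $H$, a solution for $A$ satisfies the hypothesis of (i) for $A+H$. Concavity of $\mathcal L$ gives (ii). ∎

### 5.5. Proof of Lemma 3

Invariance is clear. Part (ii) of Assumption 2 follows from standard Gaussian singular value bounds and the description of the limiting spectrum in [24].

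Put $\Sigma_O=O\Sigma O^T$. Then $\mathcal S=\mathbb E(\Sigma_O^{-1}\mid N)N$. The conditional expectation is $-2/n$ times the gradient, at $B=NN^T$, of the convex invariant function
$$B\mapsto\log\mathbb E\exp\{-\tfrac n2\operatorname{tr}\Sigma_O^{-1}B\}.$$
Hence $\mathcal S$ is obtained by multiplying the ordered singular values $s_j$ of $N$ by a bounded monotone sequence $d_j$.

Viewed as step functions on $[0,1]$, such sequences lie in a compact subset of $L^2$. For $q\ge1$,
$$n^{-1}\sum_jd_js_j^{2q}=\mathbb E\{n^{-1}\operatorname{tr}\Sigma_O^{-1}(NN^T)^q\mid N\},$$
and the inner trace converges in $L^1$ to a constant by Wick's formula. Since $\mu$ has no atoms, the limits of these functionals separate points of $L^2[0,1]$. The step functions therefore converge in probability to a deterministic function. Approximating it in $L^2(\mu)$ by a polynomial in $s^2$ proves part (iii). ∎

### 5.6. Proof of Proposition 1

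Let $\Lambda_x$ be defined like $\Lambda$, with $\tilde P$ conditioned on $x$. Under either reference law, $|\tilde x|^2$ is chi-squared. Its moment generating function and Jensen's inequality give $|\Lambda|+|\Lambda_x|\le\kappa(n+|\beta|^2)$. By convexity in $K$, the Gibbs means of $|\tilde x|^2$ obey the same bound. Therefore
$$|\Lambda(K,\beta)-\Lambda(K',\beta')|\le\kappa(n+|\beta|^2+|\beta'|^2)\big(\|K-K'\|+|\beta-\beta'|/\sqrt n\big), \tag{11}$$
and the same holds for $\Lambda_x$.

(i) We have $I(x;\text{data})=\mathbb E(\Lambda_x-\Lambda)$. Let $\mathcal E(\tilde x)$ be the exponent in (5) without $\Lambda$. Let $\tilde x'$ be drawn from $\tilde P(\cdot\mid x)$. By Jensen's inequality,
$$0\le J-I(x;\text{data})=\mathbb E\{\mathcal E(\tilde x)-\Lambda_x\}\le\mathbb E\{\mathcal E(\tilde x)-\mathcal E(\tilde x')\}=o(n).$$
For every $(K',\beta')$, the function $\exp(\Lambda_x-\Lambda)$ is a density with respect to the law of $x$. So $I(x;K',\beta')\ge\mathbb E(\Lambda_x-\Lambda)(K',\beta')$. Now use (11).

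(ii) Condition on $x,w,M$ and the two determinants of $O$. Then $O$ is uniform on a translate of $SO(p-k)\times SO(n-k)$, whose Poincaré constant is $O(1/n)$. By (11), $\Lambda$ is within $O_p(\sqrt n)$ of its conditional mean.

On the event $\{|M|^2\le\kappa n,\ [w,w]\succeq I/2\}$, this mean is $O(\sqrt n)$-Lipschitz in $(w,M)$ and $O(n)$-Lipschitz in $\hat x$. Gaussian concentration removes the dependence on $(w,M)$.

The mean is unchanged when the rows of $x$ are permuted and the determinants are multiplied by the signs of the permutations. The empirical laws of the rows converge in quadratic Wasserstein distance. Thus two independent copies of $x$ can be matched within $o_p(\sqrt n)$ by permutations of prescribed signs. Two independent copies of $\Lambda/n$ therefore differ by $o_p(1)$. Uniform integrability finishes the proof. ∎

### 5.7. Proof of Proposition 2

Let $M_0,M_1,\xi$ be independent centered Gaussian vectors with covariances $T-A^{-1}$, $T'-A^{-1}$ and $A^{-1}$. For $0\le t\le\pi/2$, put
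$$M=M_0\cos t+M_1\sin t,\qquad w=M+\xi,\qquad\sigma=A\xi.$$
Dots denote derivatives in $t$. Since $\tau(T-T')\to0$,
$$[w,w]\to I,\qquad[w,\dot M]\to0,\qquad[\sigma,\dot M]\to0. \tag{12}$$

Let $F=d\hat w/dt$. In each component define the antisymmetric matrix
$$\Omega=F\hat w^T-\hat wF^T-\hat w(\hat w^TF)\hat w^T.$$
Then $\Omega\hat w=F$. Solving $\dot O=\Omega O$ thus gives the frame model at every $t$. By (12), for every $a\in\mathcal H$,
$$\Omega a=[a,w]\dot M-[a,\dot M]w+o(1)|a|. \tag{13}$$
The error tends to zero in each $L^q$, uniformly in $a$. This uses the boundedness of the moments of $\sqrt n/s_{\min}(w)$, which holds because $A^{-1}\succeq\kappa^{-1}I$.

Let $w'$ be a posterior draw and $\sigma'=A(w'-M)$. Differentiation gives
$$\frac d{dt}\mathbb E\log Z=\mathbb E\langle\sigma',\dot M-\Omega w'\rangle.$$
Revealing $\dot M$ does not change the posterior. So $(w',M,\dot M)$ has the law of $(w,M,\dot M)$, and (12) also holds for $w'$ and $\sigma'$. By (13), the derivative is $o(n)$. The first claim follows from (6).

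For the second claim, $J(I,I+R)=I(\tilde x;R^{1/2}\tilde x+z)$. By [22], the entropies of $a+z$ and $a'+z$ differ by at most
$$\kappa\big(\sqrt n+\|a\|_{L^2}+\|a'\|_{L^2}\big)\|a-a'\|_{L^2}.$$
We may therefore replace $\tilde x$ by $x$. ∎

### 5.8. Proof of Proposition 3

**Concentration.** For $0<\delta\le1$, put $\omega=n^{-1}\operatorname{tr}\{C(A)-C(A+\delta I)\}$, where $A=A(h)$. Monotonicity gives
$$\int_0^1\omega\,dh\le\kappa\delta. \tag{14}$$
An extra observation of precision $\delta I$ estimates $w$ along the top eigenvector of its posterior covariance with mean squared error $1/\delta$. It moves the posterior mean by $n\omega$ in mean square. Hence
$$\mathbb E\|\operatorname{Cov}(w\mid O,M)\|\le1/\delta+n\omega. \tag{15}$$

For $0\preceq P\preceq I$, observe in addition the process $y_s=sPw+B_s$, $s\le\delta$, where $B$ is a Brownian motion. Let $\bar w_s$ and $\Lambda_s$ be the resulting posterior mean and log normalizing constant. Then $\mathbb E|\bar w_s-\bar w|^2\le n\omega$. By Itô's formula,
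$$\Lambda_\delta-\Lambda_0=\frac12\int_0^\delta|P\bar w_s|^2\,ds+\text{a martingale of variance }O(n).$$
Proposition 1(ii) applies to both terms on the left. Therefore
$$\mathbb E\big||P\bar w|^2-\mathbb E|P\bar w|^2\big|\le\kappa n\sqrt\omega+o(n)/\delta.$$
Each form $\langle\bar w,D\bar w\rangle$ with $\|D\|\le1$ is a difference of two such squares. Letting $\delta\to0$ in (14) proves the first two assertions.

Thus $n^{-1}\langle w^a,Dw^b\rangle$ concentrates about its mean for independent posterior draws $w^1,w^2,w^3$. For $a=b$ this is Gaussian concentration. All error terms below are understood after integration over $h$.

**The error is nondegenerate.** We show that $E\succeq\kappa^{-1}I$. Compare the law of $(\tilde x,O,M)$ with the law obtained by swapping rows 1 and 2 of one component of $\tilde x$. The rows of $\tilde x$ and of $O^TA(w-M)$ are exchangeable, and so have bounded second moments. The formula for $L$ then shows that the relative entropy between the two laws is $O(1)$.

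Suppose an estimator $t$ of $a^T\tilde x_1$ had vanishing error, for unit vectors $a$. Consider the event $\{|t-a^T\tilde x_1|<\eta<|t-a^T\tilde x_2|\}$. For small $\eta$, its probability under the first law is bounded below, since the rows of $x$ have nonsingular covariance. Its probability under the second law tends to zero. This contradicts the entropy bound.

**Integration by parts on $\mathbb O$.** Put $d=(w^1-w^2)/\sqrt2$, so that $\mathbb E\,dd^T=C$. For $\|D\|\le1$, consider the infinitesimal rotation
$$\Omega a=[a,d]Dd-[a,Dd]d .$$
This is a vector field in $O$ when $\tilde x^1,\tilde x^2$ are fixed. The joint density of these variables given $M$ is $L(w^1,M)L(w^2,M)/Z$. With $\sigma^a=A(w^a-M)$, Haar invariance gives
$$\mathbb E\operatorname{div}\Omega=\mathbb E\{\langle\sigma^1,\Omega w^1\rangle+\langle\sigma^2,\Omega w^2\rangle-\langle\sigma^3,\Omega w^3\rangle\}. \tag{16}$$

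Differentiating along the rotations of pairs of rows, we find that a component with $n'$ rows contributes
$$\frac1{n'}\sum_{i\ne j}\{-(Dd)_i^Td_i+d_j^TD_{ii}d_j-d_j^TD_{ij}d_i\}$$
to the divergence. The last terms sum to $O(|d|^2/\sqrt n)$ by the Cauchy–Schwarz inequality. So the left side of (16) is $\operatorname{tr}D(E-C)+o(n)$.

On the right side, replace the pairs $[w^a,d]$ and $[w^a,Dd]$ by their means. These are $\pm E/\sqrt2$ and $\pm\tau(CD^T)/\sqrt2$ for $a=1,2$, and zero for $a=3$. The result is $\operatorname{tr}D\{CAE-C\tau(AC)\}+o(n)$.

Write $\simeq$ for equality up to $o(n)$ in trace norm. Since $D$ is arbitrary,
$$C(A+\Gamma')\simeq I,\qquad\text{where }\ \Gamma'=(I-\tau(AC))E^{-1}.$$
It follows that $A-ACA\simeq\Gamma'-\Gamma'^TC\Gamma'$. Hence $\Gamma'\simeq\Gamma_n:=\tau(A-ACA)+\Gamma'^TE\Gamma'$. This pair is bounded, and is $\succeq0$ by (7). ∎

### 5.9. Proof of Proposition 4

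#### 5.9.1. The upper bound

**The limit function.** Fix the cells, and let $\mathcal D$ be the open set of step profiles with $\tau(A^{-1})\prec I$. The choice $T=A^{-1}+I-\tau(A^{-1})$ is admissible throughout a neighborhood of $A$. By Proposition 2 and (7), every subsequence of $J/n$ has a further subsequence converging to a locally concave function $\Phi$ on $\mathcal D$.

Where $\Phi$ is differentiable, write its gradient in $A_l$ as $\frac12\alpha_lC_l(A)$. Each $C_l$ decreases in $A$. Proposition 3, Fubini's theorem and convergence of gradients give
$$C_l(A)=(A_l+\Gamma)^{-1}\quad\text{for all }l\text{ and some pair }\Gamma=\Gamma(A)\succeq0. \tag{17}$$
This holds almost everywhere, and so at every differentiability point by continuity. By (6) and Proposition 2, also $\Phi\le\frac12\mathcal L$ and $\Phi(I+R)=i(R)$.

If $\Phi$ is differentiable at $A$ in the direction $I$, then it is differentiable at $A$. Indeed, all supergradients then have the same trace. By monotonicity, each one dominates any limit of gradients at points $A+\delta I+o(\delta)$ as $\delta\downarrow0$, so they coincide. Consequently
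$$\bar\Phi(A)=\frac1\delta\int_0^\delta\Phi(A+hI)\,dh$$
is $C^1$. Its gradient is $\frac12\alpha_l\bar C_l$, where $\bar C_l$ is the average of $C_l(A+hI)$.

**A maximum.** For $\varepsilon>0$, consider
$$\mathcal G(A,R)=\bar\Phi(A)-\Psi_A(R,\zeta(R))-\tfrac\varepsilon2\operatorname{Tr}A+\tfrac\varepsilon2\mathcal L(I-\tau(A^{-1})).$$
Maximize it over $A\in\mathcal D$ and $R\succeq0$, subject to $\rho(A,R):=r_A(\zeta(R))-R=0$. The maximum is attained, by (9), the bound $\Phi\le\frac12\mathcal L$ and the two penalties. At a maximizer, $R\succeq r_A(0)\succ0$.

By Lemma 2(i), this point also maximizes $\mathcal G$ over each of the sets $\{\rho\succeq0\}$ and $\{\rho\preceq0\}$. Thus the derivative of $\mathcal G$ vanishes in every direction in which the derivative of $\rho$ is positive definite. These directions form an open set, which is nonempty by (10). Hence the whole gradient of $\mathcal G$ vanishes.

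Put $S_l=A_l^{-1}$, $C_l^*=(A_l+\zeta(R))^{-1}$ and $P_l=\varepsilon S_l(I-\tau(S))^{-1}S_l$. We have shown that
$$\bar C_l+P_l=C_l^*+\varepsilon I,\qquad 0\preceq\bar C_l,\,C_l^*\preceq S_l,\qquad P_l\succeq0. \tag{18}$$

**The maximizer is a pair.** Take two cells in $[0,\infty)$ and let $D=A_m-A_l$. Put $b(X,X')=\operatorname{tr}(DXDX')$, which is nonnegative for $X,X'\succeq0$. By (17), $C_l-C_m=C_lDC_m$ at almost every point $A+hI$. Both $C_l$ and $C_m$ decrease in $h$, so
$$b\big(C_l(h)-C_l(h'),\,C_m(h)-C_m(h')\big)\ge0 .$$
Averaging over $h$ and $h'$ gives
$$\operatorname{tr}D(\bar C_l-\bar C_m)\ge b(\bar C_l,\bar C_m).$$
Moreover $C_l^*-C_m^*=C_l^*DC_m^*$ and $P_l-P_m=P_lDS_m+S_lDP_m$. Subtracting the equations (18) for $l$ and $m$ therefore gives
$$b(C_l^*,C_m^*)\ge b(\bar C_l,\bar C_m)+b(P_l,S_m)+b(S_l,P_m).$$
On the other hand, (18) and $C_m^*\preceq\bar C_m+P_m$ give
$$b(C_l^*+\varepsilon I,C_m^*)=b(\bar C_l,C_m^*)+b(P_l,C_m^*)\le b(\bar C_l,\bar C_m)+b(S_l,P_m)+b(P_l,S_m).$$
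Thus $\varepsilon\operatorname{tr}(D^2C_m^*)\le0$, and $D=0$.

Conjugation by $\operatorname{diag}(I,-I)$ fixes every pair and preserves all these relations. Applying the argument to $A_l$ and its conjugate shows that $A_l$ is block diagonal. Applying it to the $uu$ block of $A_l$ and to $A(\circ)$ shows that these are equal. So $A=I+R_0$ for a pair $R_0$.

For this profile $r_A\equiv R_0$, and $\Psi_A(R,\zeta(R))=i(R_0)=\Phi(A)$. Therefore $\max\mathcal G\le\kappa\delta$. Evaluate $\mathcal G$ at an arbitrary $A\in\mathcal D$ and a minimizer in (4), and let $\varepsilon,\delta\to0$. This gives $\Phi(A)\le\mathcal I(A)$.

#### 5.9.2. The lower bound

Fix $h_0\in(0,1)$, and let $h$ be uniform on $[0,h_0]$. Define
$$a=\inf\ \liminf_n\ n^{-1}\mathbb E_hJ(T,A+hI),$$
where the infimum is over all admissible sequences of dimensions, cell sizes and $T$.

Let $\varepsilon=1/(q+1)$ for a large integer $q$. Put $\lceil\varepsilon p\rceil$ rows of $U$ and $n_2=\lceil\varepsilon n\rceil$ rows of $V$ in group 2. The remaining rows form group 1, and $n_1=n-n_2$. Subscripts 1 and 2 refer to these groups.

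**Splitting the rotation.** Let $\Xi\in\mathbb O$ be an independent Haar element. Write
$$(w_1,w_2)=\Xi^Tw,\qquad(M_1,M_2)=\Xi^TM,\qquad B=\Xi^T(A+hI)\Xi .$$
Draw $O_j$ independently and uniformly, subject to $O_j\hat x_j=\hat w_j$. The *split experiment* observes $(\Xi,O_1,O_2,M)$. It is quadratic for the product reference law, with $O^*=\Xi(O_1\oplus O_2)$ in place of $O$.

We have $|O^{*T}\hat w-\hat x|\to0$ in probability. Multiply $O^*$ on the right by a small rotation that carries $\hat x$ to $O^{*T}\hat w$ and depends only on these frames. Given $(x,w,M)$, the law of the result is invariant under the stabilizer of $w$, so it is the law of $O$.

Applying Proposition 1(i) in both directions, the two experiments have the same $J$ up to $o(n)$. This remains true after adding a Gaussian observation of $\tilde x_1$ or $\tilde x_2$.

Call a bounded quantity *small* if its mean absolute value over $(h,\Xi)$ tends to zero as $n\to\infty$ and then $\varepsilon\to0$. Write $\approx$ for equality up to a small quantity.

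**Group 1.** Let $A^\circ$ be the step operator of $A+hI$ in the dimensions of group 1. Let $\Gamma=\Gamma_n(h)$ be its pair from Proposition 3, and put $m=m_{A+hI}(\Gamma)$ and $R=r_{A+hI}(\Gamma)$.

Given $(M,w_2)$, the precision of $w_1$ is $B_{11}$. Given $M$ alone, it is $B'=B_{11}-B_{12}B_{22}^{-1}B_{21}$. Outside a set of $\Xi$ of vanishing probability, both define admissible frame models. Both satisfy the monotonicity hypothesis of Proposition 3.

In each cell, the subspace orthogonal to the projections of all the removed directions has codimension $O(\varepsilon n)$. So after a rotation of coordinates, $B_{11}$ and $B'$ differ from $A^\circ$ by bounded operators of rank $O(\varepsilon n)$.

Let $A_t$, $0\le t\le1$, be the segment from $A^\circ$ to either one. For small $\varepsilon$, a single $T$ is admissible along it: add a suitable pair to $A_0^{-1}+(A_1^{-1}-A_0^{-1})_+$. By (7) and Proposition 2, the values of $J$ at $A_t+H$ and $A^\circ+H$ differ by at most $\kappa\varepsilon n+o(n)$, for all pairs $0\preceq H\preceq I$.

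Taking difference quotients in (7) gives
$$E(A_t+\delta I)\preceq E(A^\circ)+(\kappa\varepsilon/\delta+o(1))I,$$
and the same with $A_t$ and $A^\circ$ exchanged. With $\delta=\sqrt\varepsilon$, (14) yields
$$E(A_t+\delta I)\approx E(A_t)\approx E(A^\circ)\approx m. \tag{19}$$
The function $\mathcal L(A+hI+\cdot)$ is strongly concave on bounded sets of nonnegative pairs. So (19) implies that the pair given by Proposition 3 for $A_t$ is $\approx\Gamma$. Integrating (7) along the segment, whose direction has trace norm $O(n_2)$, we obtain
$$\frac{J(B_{11})-J(A^\circ)}{n_2}\approx\frac{\log\det(B_{11}+\Gamma)-\log\det(A^\circ+\Gamma)}{2n_2}.$$

The entries of the Haar conjugate $(B+\Gamma)^{-1}$ have variance $O(1/n)$. Its $(2,2)$ block is therefore within mean squared Frobenius distance $O(\varepsilon n_2)$ of the pair $m$. By the Schur determinant identity, the last display is $\approx\frac12\mathcal L(A+hI+\Gamma)+\frac12\mathcal L(m)$.

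Since $O_2x_2=w_2+o_p(\sqrt n)$, Proposition 1(i) gives
$$I(x_1;\text{split data}\mid x_2)\ge\mathbb E_\Xi J(B_{11})-o(n). \tag{20}$$

**Group 2.** Let $\bar w_j=\mathbb E(w_j\mid\Xi,O_1,M)$. Then
$$\bar w_2=M_2-B_{22}^{-1}B_{21}(\bar w_1-M_1).$$
By Proposition 3 for $B'$, the pairs $[w_2,\bar w_2]$ and $[\bar w_2,\bar w_2]$ both concentrate at $I-E_2$, where
$$E_2\approx\tau\big(B_{22}^{-1}+B_{22}^{-1}B_{21}(B'+\Gamma)^{-1}B_{12}B_{22}^{-1}\big).$$
By Schur complementation, the operator inside equals $\{([(B+\Gamma)^{-1}]_{22})^{-1}-\Gamma\}^{-1}$. Hence $E_2\approx(m^{-1}-\Gamma)^{-1}=(I+R)^{-1}$.

Up to $o_p(1)$, the normalized Gram matrices of $(w_2,\bar w_2)$ agree with those of $(w,M)$ in the frame model $(I,E_2^{-1})$. A rotation therefore couples $O_2^T\bar w_2$, within $o_p(\sqrt n)$, to the statistic $O^TM$ of that model. The latter is the output of a Gaussian channel with precision $E_2^{-1}-I$. By Propositions 1 and 2,
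$$n_2^{-1}I(x_2;\text{split data})\ge i(R)-\text{small}. \tag{21}$$
Applying Lipschitz approximations of the channel's posterior mean to each row also estimates $x_2$ with error $\preceq e(R)+\text{small}$.

**Comparing the groups.** For a pair $0\preceq H\preceq I$, let $y_j$ be an observation of $\tilde x_j$ with precision $\delta H$, where $\delta=\sqrt\varepsilon$. Group 1 is covered by $q$ sets with the dimensions of group 2. In the original experiment, exchangeability and subadditivity of information for conditionally independent observations give
$$I(\tilde x;y_1\mid\text{data})\le q\,I(\tilde x;y_2\mid\text{data}).$$
Both informations are increments of $J$, so the inequality holds in the split experiment up to $o(n)$.

There, conditioning also on $w_2$ bounds the left side below by $\frac12\delta n_1\mathbb E_\Xi\operatorname{Tr}\{HE(B_{11}+\delta I)\}-o(n)$. The right side is at most $\frac12\delta qn_2\{\operatorname{Tr}(He(R))+\text{small}\}$. By (19),
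$$m\preceq e(R)+\text{small}. \tag{22}$$

**Conclusion.** The exact inequality $m\preceq e(R)$ says that $\zeta(R)\preceq\Gamma$. Fix $\eta>0$. Since $\Gamma$ is uniformly bounded, Lemma 2(i) and compactness give $\Psi_{A+hI}(R,\Gamma)\ge\mathcal I(A)-\eta$ whenever $h_0$ and the error in (22) are sufficiently close to zero. Otherwise we use (9).

We also have
$$\Psi_{A+hI}(R,\Gamma)=i(R)+\tfrac12\mathcal L(A+hI+\Gamma)+\tfrac12\mathcal L(m).$$
Adding (20) and (21) by the chain rule therefore gives
$$a\ge(1-\varepsilon)a+\varepsilon\{\mathcal I(A)-\eta-o(1)\},\qquad\varepsilon\to0 .$$
So $a\ge\mathcal I(A)-\eta$. By (7), $\liminf J(T,A)/n\ge a-\kappa h_0$. Let $h_0\to0$ and then $\eta\to0$. ∎

### 5.10. Proof of Theorem 1

First let $H\succ0$.

**Coupling with the frame model.** Partition $[0,\infty)$ into finitely many intervals of positive $\mu$-mass, whose endpoints are not atoms of $\nu$. Let $T$ be the step function equal to $\nu(\text{cell})/\pi(\text{cell})$. By Lemma 1, $T\succ0$ and $\tau(T)=I$.

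Divide the ordered singular vectors of $Y$ into consecutive blocks of the corresponding deterministic sizes. Rotate each block by an independent Haar matrix, using the same one for left and right vectors. Let $O'\in\mathbb O$ have the resulting vectors as rows. By Assumption 2(i), given $x$ and $O'\hat x$, the element $O'$ is uniform among those with that image of $\hat x$.

Each block of $O'x$ is a uniform orthonormal frame times the square root of its Gram matrix. By Lemma 1(i), that Gram matrix divided by the block size tends to $T_l$. Replace it by an independent Wishart matrix with scale $T_l$. This produces $w\sim N(0,T)$, independent of $x$, with $|w-O'x|=o_p(\sqrt n)$. A small rotation then turns $O'$ into the rotation $O$ of the frame model.

Realize the frame model $(T,T^{-1}+H)$ by observing $\tilde x$ with precision $H$ and the same noise as in $y_H$. Its $(K,\beta)$ is close, in the sense of Proposition 1, to
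$$K'=O'^TT^{-1}O'+H,\qquad\beta'=H^{1/2}y_H .$$
Hence $I(x;Y,y_H)\ge J(T,T^{-1}+H)-o(n)$.

**The reverse inequality.** Let $\mathbb Q=\mathbb Q_n\otimes N(0,I)$. Under $\mathbb Q$, the element $O'$ is Haar distributed, so $\exp\{\Lambda(K',\beta')-\frac12\log\det T\}$ has mean one. The variational inequality for relative entropy gives
$$\begin{aligned}I(x;Y,y_H)&=\mathbb E\operatorname{KL}(P_{Y,y_H|x}\|\mathbb Q)-\operatorname{KL}(P_{Y,y_H}\|\mathbb Q)\\&\le\mathbb E\operatorname{KL}(P_{Y|x}\|\mathbb Q_n)+\tfrac n2\operatorname{Tr}H-\mathbb E\Lambda(K',\beta')+\tfrac12\log\det T+o(n).\end{aligned}$$
By (5), $J(T,T^{-1}+H)=\frac n2\operatorname{Tr}H-\mathbb E\Lambda(K,\beta)+o(n)$. Put $A=T^{-1}$. Lemma 1(ii) and Propositions 1 and 4 show that every limit point of $n^{-1}I(x;Y,y_H)$ lies in
$$\big[\,\mathcal I(A+H),\ \mathcal I(A+H)+\tfrac12\{\mathcal L(A_*)-\mathcal L(A)\}\,\big]. \tag{23}$$

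**Refining the partition.** As the partition is refined, $A\to A_*$ $\pi$-almost everywhere, by differentiation of measures. By operator convexity of the inverse, $A$ is bounded by the cell averages of $A_*$. Hence $A\to A_*$ in $L^1(\pi)$. Since $\operatorname{Tr}A^{-1}$ is bounded, also $\mathcal L(A)\to\mathcal L(A_*)$.

Because $H\succ0$, the functions $\Psi_{A+H}$ and $r_{A+H}$ converge uniformly on bounded sets. Compactness of the solutions gives $\liminf\mathcal I(A+H)\ge\mathcal I(A_*+H)$.

Conversely, fix a small $h>0$ and take a minimizer for $A_*+H-hI$. By (10), it satisfies the hypothesis of Lemma 2(i) for $A+H$ when the partition is fine. With Lemma 2(ii), this gives
$$\limsup\mathcal I(A+H)\le\mathcal I(A_*+H-hI)+\kappa h\le\mathcal I(A_*+H)+\kappa h .$$
So both endpoints in (23) tend to $\mathcal I(A_*+H)$.

Finally, replacing $H$ by $H+hI$ changes both sides of the theorem by at most $\kappa h$. This extends the result to all $H\succeq0$. ∎

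### 5.11. Proofs of Theorem 2 and Corollary 1

Let $E(h)$ be the error of any minimizer for $A_*+hI$. The function $H\mapsto n^{-1}I(x;Y,y_H)$ is concave. Its gradient is half the pair of mean posterior covariances, which decreases in $H$. Compare its difference quotients in positive and negative semidefinite directions with Theorem 1 and Lemma 2(ii). For $0\le h'<h<h''$, this gives
$$E(h'')-o(1)\preceq E_n(h)\preceq E(h')+o(1). \tag{24}$$

Thus $E(h)$ increases to a limit $E^*$ as $h\downarrow0$, and $E^*\preceq E(0)$ for every choice of $E(0)$. By compactness and the continuity of $h\mapsto\mathcal I(A_*+hI)$, the pair $E^*$ is itself the error of a minimizer for $A_*$. Part (i) follows from (24).

For part (ii), let $\bar V=\mathbb E(V\mid Y,y_{hI})$. For a unit vector $a\in\mathbb R^k$,
$$\mathbb E|\Pi Va|^2\le\mathbb E|\bar Va|^2+\kappa\,\mathbb E\|\operatorname{Cov}(x\mid Y,y_{hI})\|.$$
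The first term equals $n\,a^T(I-E_{n,v}(h))a$. The argument for (15) bounds the second by $\kappa/h+\kappa n|E_n(h)-E_n(2h)|$. Divide by $n$ and use part (i). The proof for $U$ is the same.

For Corollary 1, the columns of $Y$ are exchangeable, so the last row $V_n$ of $V$ has error $E_{n,v}(h)$ when all the side information is given. Removing its own side information increases the trace of the error by at most $h\,\mathbb E|V_n|^4$, by the formula $-\mathbb E\operatorname{Cov}^2$ for the derivative. The corollary follows from part (i). ∎
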